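# Stationary distributions in nearly linear time, however slowly the chain mixes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given any irreducible Markov chain with $m$ transitions, we compute every stationary probability to relative error $\epsilon$ in $m\,\mathrm{polylog}(m/\epsilon)$ expected arithmetic operations. The bound does not depend on the mixing time, the smallest stationary probability or the transition probabilities, and the output is always correct. The same bound holds for expected hitting times, absorption probabilities, and all diagonally dominant M-matrix systems with a nonnegative right-hand side. We also compute the Perron root of an arbitrary nonnegative matrix in nearly linear time, with no condition number in the bound.

## 1. Introduction

Lee, Ozdaglar and Shah [LOS] estimate a stationary probability $\pi_i$ to relative error $\epsilon$ from $\tilde O(t_{\rm mix}/(\pi_i\epsilon^2))$ simulated steps. Their method meets two obstacles: rare states and slow mixing. They illustrate the second with a "magnet" chain, a birth-and-death chain with two deep wells. Both $1/\pi_i$ and $t_{\rm mix}$ can be exponential in the number $n$ of states, even on an unweighted digraph of out-degree two.

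We remove both obstacles for finite chains whose transition probabilities can be read.

### 1.1 Previous results

- **Local algorithms.** Faster local estimators are known for reversible chains [BPP] and for PageRank [WWWY]. They rely on fast mixing.
- **Direct methods.** Subtraction-free elimination [GTH, OC] gives relative accuracy for every chain in $O(n^3)$ floating-point operations. In exact arithmetic, general linear solvers take $O(n^\omega)$ or $O(mn)$ operations.
- **Directed Laplacian solvers.** Cohen et al. [C16, C17, C18] compute $\pi$ to error $\eta$ in norm in time $m\,\mathrm{polylog}(n\,t_{\rm mix}/\eta)$. Relative accuracy requires $\eta\le\epsilon\min_i\pi_i$. Both $\log t_{\rm mix}$ and $\log(1/\eta)$ can therefore be $\Omega(n)$.
- **Entrywise solvers.** Ghadiri, Nguyen and Yang [GNY] solve row diagonally dominant M-matrix systems to relative accuracy in $mn^{1+o(1)}\mathrm{polylog}(U\kappa/\epsilon)$ bit operations. Here the entries are integers bounded by $U$, and $\kappa$ is the condition number. For floating-point input their bound is cubic. Farfan, Ghadiri and Yang [FGY] obtain $m2^{O(\sqrt{\log n})}\mathrm{polylog}(U/\epsilon)$ for *symmetric* integer systems.
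- **Perron roots.** Ahmadinejad, Jambulapati, Saberi and Sidford [AJSS] achieve nearly linear time up to factors polylogarithmic in the condition numbers of the Perron vectors. These condition numbers can be exponential even for 0/1 matrices.

To my knowledge, no subquadratic algorithm was known for computing the stationary distribution of a general sparse chain to constant relative error.

### 1.2 New results

The *size* $m$ of an $n\times n$ matrix is $n$ plus its number of nonzero entries. Write $x\approx_\epsilon y$ if $e^{-\epsilon}y\le x\le e^\epsilon y$ in every entry. Throughout, $0<\epsilon\le1/2$.

Time counts arithmetic operations and comparisons, as in [C18]. Section 7 treats finite precision. The algorithms are randomized, but their outputs are always correct.

**Theorem 1.** Given an irreducible transition matrix or rate matrix of size $m$, with stationary distribution $\pi$, one can compute $\tilde\pi\approx_\epsilon\pi$ in expected time $m\,\mathrm{polylog}(m/\epsilon)$.

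**Theorem 2.** Let $A\ge0$ have size $m$ and zero diagonal, let $s\ge0$ be a vector, and suppose $M=\mathrm{diag}(s+A\mathbf 1)-A$ is nonsingular. Given $A$, $s$ and $b\ge0$, one can compute $x\approx_\epsilon b^{\top}M^{-1}$ and $y\approx_\epsilon M^{-1}b$ in expected time $m\,\mathrm{polylog}(m/\epsilon)$.

Theorem 2 gives, from all starting states at once, the expected time to hit a set and the probability of hitting one set before another. It also gives personalized PageRank with no dependence on the teleportation probability.

**Theorem 3.** Let $A\ge0$ have size $m$, with nonzero entries in $[2^{-\Lambda},2^\Lambda]$, where $\Lambda\ge1$.

1. If $A\neq0$ is irreducible, one can compute $s>0$ and $\phi>0$ with $A\phi\approx_\epsilon s\phi$ in expected time $m\,\mathrm{polylog}(m\Lambda/\epsilon)$. In particular $s\approx_\epsilon\rho(A)$.
2. Given $0<\gamma<1$ with $\rho(A)\le1-\gamma$, and $b\ge0$, one can compute $x\approx_\epsilon(I-A)^{-1}b$ in expected time $m\,\mathrm{polylog}(m\Lambda/(\gamma\epsilon))$.

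Here $\log\Lambda$ is the bit length of a floating-point exponent. For the spectral radius of a reducible matrix, apply part 1 to its strong components.

Theorem 1 is optimal up to logarithmic factors, even for one state of constant probability. In the symmetric magnet chain, halving any one rightward rate in the middle third changes $\pi_1$ by a factor tending to $4/3$. Any algorithm that estimates $\pi_1$ within 10% must therefore read $\Omega(m)$ entries.

### 1.3 Approach and credit

The only linear-algebraic black box is a solver with additive error. The proof has four parts.

1. For a walk of bounded expected lifetime, we find a sequence of overlapping clusters of linear total size. States in one cluster reach each other with non-negligible probability, and almost every entire trajectory passes through the clusters in order (§3).
2. Sweeping through these clusters computes arbitrarily small probabilities to relative accuracy. Each cluster is used only polylogarithmically many times (§4).
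3. Using this routine, $O(\log n)$ rounds of contraction remove all deep wells (§5).
4. A recursion on cluster diameter gives Perron roots (§6).

Several ingredients come from earlier work. The logarithmic probability distance and decreasing thresholds appear in [GNY, FGY]. Overlapping ball growing comes from directed path covers and padded decompositions [HJS, Li]. Heavy/light sampling and diameter halving come from negative-weight shortest paths [BNW, BCF]. Residual pushing is as in [ACL], and aggregation of wells goes back to [SA]. The rounds in §5 are modelled on Lovász's parallel algorithm for minimum arborescences [Lov].

## 2. Preliminaries

Logarithms are in base 2. Vectors to the left of a matrix are row vectors. The index set is $V$. The volume of a set is its cardinality plus the number of nonzero entries in its rows, so $\mathrm{vol}(V)=m$. The coordinate projection onto $U$ is $\Pi_U$.

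**Green matrices.** For $A\ge0$ with $\rho(A)<1$, let $G=\sum_{k\ge0}A^k$. The weight of a path is the product of its entries of $A$, and paths may repeat vertices. Thus $G(u,v)$ is the total weight of paths from $u$ to $v$.

Let $h(u,v)$ be the weight of those paths that visit $v$ only at the end. Define $G_U$ and $h_U$ in the same way using paths inside $U$, and extend them by zero.

We have $G(u,v)=h(u,v)G(v,v)$. Also, $h(u,v)G(v,w)$ is the weight of the paths from $u$ to $w$ that visit $v$. Hence
$$G(u,v)G(v,w)\le G(v,v)G(u,w).\tag{1}$$

Call $Q\ge0$ **$T$-transient** if $Q\mathbf1\le\mathbf1$ and its Green matrix satisfies $G\mathbf1\le T\mathbf1$. Such a matrix describes a killed walk of expected lifetime at most $T$, and $h$ is then a hitting probability. Principal submatrices are again $T$-transient. Summing (1) gives
$$xG\le nT\,x\qquad\text{whenever }x=bG\text{ with }b\ge0.\tag{2}$$

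**Covering paths.** For $C\subseteq V$ put $E_C=(I+G_CA)\Pi_{V\setminus C}$. Splitting paths at their first vertex outside $C$ gives $G=G_C+E_CG$. For a sequence $C_1,\dots,C_k$, writing $E_j=E_{C_j}$, we obtain
$$G=\sum_{j=1}^kE_1\cdots E_{j-1}G_{C_j}+E_1\cdots E_kG.\tag{3}$$

A path is **covered** if its vertex sequence is a concatenation of $k$ possibly empty segments, the $j$th lying in $C_j$. If such a decomposition exists, taking each segment as long as possible finds one. So the sum in (3) counts the covered paths, and the last term counts the uncovered ones. For a killed walk started at $u$, the probability that the whole trajectory is uncovered is $(E_1\cdots E_k\mathbf1)(u)$.

We use three known results.

**Fact 4 (additive solver).** Let $A\ge0$ have size $m$ and $\rho(A)<1$, and let $K$ be a given bound on the entries of $G$. Given $b$ and $0<\eta\le1/2$, one can compute $bG$ or $Gb$, with error at most $\eta\|b\|_1$ in each entry, in expected time $m\,\mathrm{polylog}(mK/\eta)$.

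This is [AJSS, Theorem 2], run with the solver of [C18]. That theorem bounds the residual with high probability. The residual can be checked, so restarting makes the output always correct. Theorems 1 and 2 need only substochastic $A$, for which the reduction is in [C16].

**Fact 5 (perturbation; see [OC]).** Let $a'\approx_\delta a$ be the off-diagonal rates of two irreducible chains on $n$ states. For every invariant measure $\pi$ of $a$, there is an invariant measure $\pi'$ of $a'$ with $\pi'\approx_{(n-1)\delta}\pi$.

Indeed, by the Markov chain tree theorem, an invariant measure is given by polynomials of degree $n-1$ in the rates, with nonnegative coefficients.

**Fact 6 (shortest paths [BNW, HJS]).** In a digraph of size $m$ with integer lengths bounded in absolute value by $W$, one can find single-source distances or a negative cycle in time $m\,\mathrm{polylog}(mW)$.

## 3. An ordered cover of a random walk

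A **$D$-query on $U$** specifies a nonempty $S\subseteq U$ and one of the vectors $g=\mathbf1_SG_U$ or $g=G_U\mathbf1_S$. It returns any $\tilde g$ with
$$|\tilde g-g|\le\tfrac12(g+2^{-D}).$$

**Proposition 7.** There is an absolute constant $c_0\ge2$ with the following property. Let $Q$ be $T$-transient of size $m$, let $0<\beta\le1$, and let $\Delta\ge\log(8mT)$ be an integer. One can compute an integer $D\le c_0\Delta\beta^{-1}\log^2(2m)$ and nonempty sets $C_1,\dots,C_k$ such that:

- (a) $\sum_j\mathrm{vol}(C_j)\le(1+\beta)m$;
- (b) $G(u,v)\ge2^{-D}$ whenever $u,v$ lie in the same $C_j$;
- (c) $E_1\cdots E_k\mathbf1\le2^{-\Delta}\mathbf1$.

The algorithm makes $D$-queries on sets of expected total volume $O(m\log^2(2m))$. Its other work takes expected time $m\,\mathrm{polylog}(mD)$.

*Proof.* Set
$$L=\lceil3\log(2m)\rceil,\qquad q=\lceil4L/\beta\rceil,\qquad r=(3q+2)(\lceil\log m\rceil+1),$$
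$$R=2r+6q+8,\qquad D=3\Delta R.$$

**Distances.** For $u,v\in U$ define
$$d_U(u,v)=-\frac{\log h_U(u,v)}{3\Delta}\in[0,\infty].$$
It vanishes on the diagonal and satisfies the triangle inequality, by the strong Markov property. Distances to and from sets are minima. Call a path $v_0,v_1,\dots$ in $U$ **$U$-tame** if $d_U(v_i,v_j)\le1$ for all $i\le j$.

We have $h_U\le G_U\le Th_U$. So for a query of $\mathbf1_SG_U$, the number $\tilde g(v)+2^{-D}$ lies between $1/2$ and $3nT$ times
$$\max\Big\{2^{-D},\ \max_{u\in S}h_U(u,v)\Big\}.$$
Taking its logarithm to the nearest integer, by binary search, gives a *forward estimate* $f$ with
$$|f(v)-\min\{d_U(S,v),R\}|\le1.$$
It has three properties:

- $d_U(S,v)\le s$ implies $f(v)\le s+1$.
- For $s\le r+1$, $f(v)\le s$ implies $d_U(S,v)\le s+1$.
- Along a $U$-tame path, $f(v_j)\le f(v_i)+3$ for $i\le j$.

The other kind of query gives a *backward estimate* $f'$ of $d_U(\cdot,S)$. It has the analogous properties, with $f'(v_i)\le f'(v_j)+3$ for $i\le j$.

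Let $\mu=\mathrm{vol}(\cdot)/\mathrm{vol}(U)$. Call $t$ *thin* for $f$ if $\mu\{t<f\le t+3\}\le1/q$. By pigeonhole, every interval $[s,s+3q-3]$ contains a thin value.

**One split.** We find subsets $U_1,C,U_2$ of $U$, possibly empty, such that:

- (i) $\mu(U_1),\mu(U_2)\le3/4$ and $\mu(U_1)+\mu(C)+\mu(U_2)\le1+2/q$;
- (ii) $d_U(u,v)\le R$ for all $u,v\in C$;
- (iii) every $U$-tame path is covered by $(U_1,C,U_2)$.

Draw $N=\lceil8\ln(4m)\rceil$ independent samples $z_i$ from $\mu$, and compute both estimates for each $\{z_i\}$. Call $u$ *out-heavy* if the estimate of $d_U(u,z_i)$ is at most $r+1$ for more than half of the indices $i$. Define *in-heavy* using $d_U(z_i,u)$. Let $H$ be the set of vertices that are both. Two majorities intersect, so $d_U(u,v)\le2r+4$ for all $u,v\in H$.

*Case 1: $\mu(H)\ge1/2$.* Compute the forward and backward estimates $f,f'$ for $H$, and thin values $t,t'\in[1,3q-2]$ for them. Put
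$$U_1=\{f>t\},\qquad C=\{f\le t+3,\ f'\le t'+3\},\qquad U_2=\{f\le t+3,\ f'>t'\}.$$
Both $U_1$ and $U_2$ avoid $H$. Together with thinness this gives (i). Every vertex of $C$ is within $3q+2$ of $H$ in both directions, which gives (ii).

For (iii), cut a tame path just before its first vertex with $f\le t$. The first part lies in $U_1$, and the rest lies in $\{f\le t+3\}$. Cut the rest just after its last vertex with $f'\le t'$. The two pieces lie in $C$ and $U_2$ respectively.

*Case 2: $\mu(H)<1/2$.* Suppose the set $S$ of vertices that are not out-heavy has $\mu(S)>1/4$. Otherwise the same holds for the vertices that are not in-heavy, and we reverse all directions and the order of $U_1,U_2$.

We maintain a set $S$, its forward estimate $f$, and a number $s$ with $\mu\{f\le s\}\ge1/4$. Initially $s=1$. Choose a thin $t\in[s,s+3q-3]$.

If $\mu\{f\le t+3\}\le3/4$, return $(\{f>t\},\emptyset,\{f\le t+3\})$. This satisfies (i)–(iii).

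Otherwise
$$\mu\{v:d_U(S,v)\le s+3q+1\}>3/4.\tag{4}$$
If $|S|>1$, divide $S$ into two halves and compute their forward estimates. By (4), one of these is at most $s+3q+2$ on a set of measure at least $1/4$. Continue with that half, and with $s$ increased by $3q+2$. If $|S|=1$, restart the split with fresh samples.

There are at most $\lceil\log m\rceil$ halvings, so $s+3q+1\le r$ throughout. A restart therefore exhibits a vertex that is not out-heavy, although its out-ball of radius $r$ has measure above $3/4$. At most half of the samples can lie in that ball. By Hoeffding's inequality and a union bound over vertices and directions, this has probability at most $2me^{-N/8}\le1/2$. So a split takes $O(\log(2m))$ queries on $U$ in expectation.

**Recursion.** The sequence for $U$ consists of the sequence for $U_1$, then $C$, then the sequence for $U_2$. Empty sets are omitted. Start with $U=V$.

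By (i), there are at most $L$ levels. Each level multiplies the total volume of finished clusters and pending sets by at most $1+2/q$. Since $(1+2/q)^L\le e^{\beta/2}\le1+\beta$, part (a) follows. The sets that are split have total volume at most $2mL\le8m^2$, and the first of these bounds gives the stated cost. Part (b) follows from (ii) and $G\ge h_U$.

For (c), fix the construction and start the walk anywhere. Consider a set $U$ that was split. If some subpath inside $U$ is not $U$-tame, the walk goes from some $u$ to some $v$ with $h_U(u,v)<2^{-3\Delta}$ without leaving $U$. Summing over the starting time of this passage and over $v$, this has probability at most $T|U|2^{-3\Delta}$.

Summing over all $U$ gives at most $8m^2T2^{-3\Delta}\le2^{-\Delta}$. Outside this event, applying (iii) recursively covers the whole trajectory. ∎

## 4. Relative accuracy for walks of bounded lifetime

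**Proposition 8.** Given a $T$-transient $Q$ of size $m$ and any $b\ge0$, one can compute $x\approx_\epsilon bG$, or $x\approx_\epsilon Gb$, in expected time $m\,\mathrm{polylog}(mT/\epsilon)$.

*Proof.* First consider $x^*=bG$. Apply Proposition 7 with $\beta=1$ and $\Delta=\lceil\log(8mT)\rceil$. Then $D=\mathrm{polylog}(mT)$, so Fact 4 answers the queries within the time bound. Put
$$N=D+\lceil\log(128m^2/\zeta)\rceil,$$
where $\zeta=(\epsilon/(mTD))^{c}$ and the constant $c$ is large enough that $4m^2NT\zeta\le\epsilon/4$.

**Algorithm.** Start with $x=0$ and residual $r=b$. While $r\ne0$, perform the following *sweep*.

Set $\theta=\max_vr(v)/(16m)$. Go through $j=1,\dots,k$ in order. If some $v\in C_j$ has $r(v)\ge\theta$, *push* $C_j$:

1. Use Fact 4 to compute $y\ge0$, supported on $C_j$, such that every entry of $e=|y-rG_{C_j}|$ is at most $\zeta2^{-D-1}\theta$.
2. Set $x\leftarrow x+y$ and $r\leftarrow(r+yQ)\Pi_{V\setminus C_j}$.
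3. If this is the $N$th push of $C_j$, permanently *retire* its vertices. In every push, discard the residual at all retired vertices.

A cluster whose vertices are all retired is never pushed. So each cluster is pushed at most $N$ times, and there are at most $2mN$ pushes.

**The threshold decreases.** Whether $C_j$ is pushed or skipped, the new residual is at most $rE_j+e_j$, for some $e_j\ge0$ with $\|e_j\|_1\le|C_j|\theta$. For a push take $e_j=eQ$. For a skip take $e_j=r\Pi_{C_j}$.

Each $E_j$ is substochastic, and $\|r\|_1\le16m^2\theta$ at the start of the sweep. Hence throughout the sweep, including just before a discard,
$$\|r\|_1\le16m^2\theta+2m\theta\le32m^2\theta.\tag{5}$$
By Proposition 7(c), at the end of the sweep
$$\|r\|_1\le\frac{16m^2\theta}{8m}+2m\theta=4m\theta.$$
So the next threshold is at most $\theta/4$. In particular every sweep contains a push, and the algorithm terminates.

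**Accuracy.** Let $z=x+rG$. Initially $z=x^*$, and at termination $z=x$. We show by induction that each push changes $z$ by at most $2nT\zeta x^*$ entrywise. The accumulated change is then always at most $(\epsilon/4)x^*$, so we may assume $z\le2x^*$.

When $C_j$ is pushed, some $u\in C_j$ has $r(u)\ge\theta$. By Proposition 7(b),
$$x^*(v)\ge\tfrac12r(u)G(u,v)\ge2^{-D-1}\theta\qquad\text{for all }v\in C_j.\tag{6}$$
Thus $e\le\zeta x^*$. With the exact value $y=rG_{C_j}$, step 2 would preserve $z$, because $G=G_{C_j}+E_jG$. The error in $y$ changes $z$ by at most $e+eQG=eG$. By (2), this is at most $nT\zeta x^*$.

Now suppose residual is discarded at $v$. Let $\theta_0$ be the threshold at the first push of the cluster that retired $v$. The threshold at least halves between sweeps, so $\theta\le2^{1-N}\theta_0$. By (5), and by (6) applied at that first push, the discarded amount is at most
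$$32m^2\,2^{1-N}\theta_0\le128m^22^{D-N}x^*(v)\le\zeta x^*(v).$$
By (2) again, step 3 changes $z$ by at most $nT\zeta x^*$. This completes the induction.

**Time.** By (5), step 1 needs Fact 4 only with $\eta=\zeta2^{-D-6}/m^2$. So a push costs $\mathrm{vol}(C_j)\,\mathrm{polylog}(mT/\epsilon)$.

Skipped clusters need not be examined. Keep the residuals in a heap, and keep for each vertex a sorted list of its clusters. At the start of a sweep, put in a priority queue the first cluster of each vertex with $r(v)\ge\theta$. When a push raises a residual to at least $\theta$, queue the next cluster containing that vertex, if there is one. The queued clusters are exactly those that must be pushed, and all this work can be charged to the pushes.

**Multiplying on the other side.** Use Fact 4 to find $\nu$ within $1/(4n)$ of $\mathbf1^{\top}G$ in each entry. Then $0<\nu\le2nT$ and $\nu Q\le\nu-\frac12\mathbf1^\top$. The matrix
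$$\hat Q(v,u)=\nu(u)Q(u,v)/\nu(v)$$
therefore has row sums at most $1-1/(4nT)$, so it is $4nT$-transient. Its Green matrix satisfies
$$(Gb)(u)=\nu(u)^{-1}\sum_v\nu(v)b(v)\hat G(v,u).$$
Apply the first part to $\hat Q$. ∎

## 5. Arbitrary Markov chains

Invariant measures depend only on the off-diagonal rates $a(u,v)$. Put $a(u)=\sum_{v\ne u}a(u,v)$. The jump chain $P(u,v)=a(u,v)/a(u)$, $u\neq v$, has invariant measure $\pi(u)a(u)$. So we may assume that $n\ge2$ and that $P$ is stochastic with zero diagonal.

Let $\tau_W$ and $\tau_W^+$ be the first times $t\ge0$ and $t\ge1$, respectively, at which the chain is in $W$. An **instance** $(P,W,T)$ consists of such an irreducible $P$ and a nonempty set $W$ of *terminals*, with $\mathbb E_u\tau_W^+\le T$ for every $u$.

For an instance, $Q=P\Pi_{V\setminus W}$ is $T$-transient. In this section $G$ and $h$ refer to $Q$. Since $\pi(I-Q)=\pi\Pi_W$,
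$$\pi=\sum_{w\in W}\pi(w)G(w,\cdot).\tag{7}$$

With one terminal, (7) is the excursion formula used in [LOS], and Proposition 8 evaluates it. But $T$ may then be arbitrarily large. We therefore start with $W=V$ and $T=1$, and contract wells while reducing the number of terminals.

**Lemma 9.** Let $(P,W,T)$ be an instance with at most $n$ states, size at most $m$, and $|W|\ge2$. Let $0<\delta\le1/(16n^2)$. In expected time $m\,\mathrm{polylog}(mT/\delta)$ one can compute:

- an instance $(P',W',T')$, with no more states and no larger size, such that $|W'|\le\frac78|W|$ and $T'=2^{15}n^3T/\delta$;
- a map $v\mapsto[v]$ from old states to new states, and numbers $c(v)>0$, such that $c(v)\pi'([v])\approx_{2n\delta}\pi(v)$ for a suitably scaled invariant measure $\pi'$ of $P'$.

It is essential that $T'$ is linear in $T$, because the lemma is applied $O(\log n)$ times.

*Proof.* Write $\omega(v,w)=\Pr_v[X_{\tau_W}=w]$.

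**Step 1: basins.** We find disjoint sets $B_w\ni w$, for $w\in W$, such that
$$v\in B_w\ \Rightarrow\ \omega(v,w)\ge\tfrac12,\qquad v\notin B_w\ \Rightarrow\ \omega(v,w)\le1-\tfrac1{8n^2}.\tag{8}$$

Number the terminals $1,\dots,|W|$, and let $Y=X_{\tau_W}$. For $v\notin W$ and any function $\psi$ supported on $W$, we have $\mathbb E_v\psi(Y)=(GP\psi)(v)$. So two calls to Fact 4 give all $\mathbb E_vY$ and $\mathbb E_vY^2$ within $1/(24n)$.

Let $j$ be the integer nearest the estimate of $\mathbb E_vY$. The two estimates give $\mathbb E_v(Y-j)^2$ within $1/8$. Put $v$ in $B_j$ if this last estimate is at most $1/4$. Put each terminal in its own basin.

If $v$ is put in $B_j$, then $1-\omega(v,j)\le\mathbb E_v(Y-j)^2\le3/8$. Conversely, if $\omega(v,w)\ge1-1/(8n^2)$, then $j=w$ and $\mathbb E_v(Y-w)^2\le1/8$, so $v\in B_w$. This proves (8).

**Step 2: cores.** Define
$$y_w=G_{B_w}(w,\cdot),\qquad \ell_w=\sum_{u\in B_w,\ v\notin B_w}y_w(u)P(u,v).$$
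Then $y_w(w)=1$, and $\ell_w$ is the probability that the chain started at $w$ leaves $B_w$ before returning to $w$. It is positive because the other terminals lie outside $B_w$.

The basins are disjoint, so Proposition 8 computes all $\tilde y_w\approx_\delta y_w$, and hence all $\tilde\ell_w\approx_\delta\ell_w$, within the time bound. Put $\Gamma=6T/\delta$ and define the *core*
$$K_w=\{w\}\cup\{v\in B_w:\tilde y_w(v)\ge\Gamma\tilde\ell_w\}.$$
Then
$$y_w\ge\tfrac12\Gamma\ell_w\ \text{ on }K_w\setminus\{w\},\qquad y_w\le2\Gamma\ell_w\ \text{ on }B_w\setminus K_w.\tag{9}$$

We claim that for $v\in B_w\setminus\{w\}$,
$$y_w(v)\le\frac{\pi(v)}{\pi(w)}\le y_w(v)+3T\ell_w.\tag{10}$$
The lower bound follows from (7). For the upper bound, first note that $G(w,v)\le y_w(v)+T\ell_w$, because the visits not counted by $y_w$ occur after an exit from $B_w$.

Next let $R(w',w)=\Pr_{w'}[X_{\tau_W^+}=w]$. The restriction of $\pi$ to $W$ is invariant for $R$, and $1-R(w,w)\le\ell_w$. Since $h(w',v)\omega(v,w)\le R(w',w)$, (8) gives
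$$G(w',v)\le Th(w',v)\le2TR(w',w).$$
Therefore
$$\sum_{w'\ne w}\pi(w')G(w',v)\le2T\sum_{w'\neq w}\pi(w')R(w',w)=2T\pi(w)\big(1-R(w,w)\big)\le2T\pi(w)\ell_w.$$
With (7), this proves (10). By (9) and (10), $\pi(v)/\pi(w)\approx_\delta y_w(v)$ on $K_w$.

**Step 3: contraction.** For $v\in K_w$ put $[v]=w$ and $\alpha(v)=\tilde y_w(v)$. Outside the cores put $[v]=v$ and $\alpha(v)=1$. Define rates between distinct new states by
$$a'(x,x')=\sum_{[u]=x,\ [v]=x'}\alpha(u)P(u,v).$$
Let $P'$ be their jump chain, and put $c(v)=\alpha(v)/a'([v])$.

Suppose $\alpha(u)$ were replaced by $\alpha^*(u)=\pi(u)/\pi([u])$. Then the restriction of $\pi$ to the new states would be invariant for these rates, because the stationary flow into any set equals the flow out of it. We have $\alpha\approx_{2\delta}\alpha^*$. So Fact 5 gives the asserted relation between $\pi$ and $\pi'$.

From a state outside the cores, $P'$ moves exactly as $P$ does until a core is entered. Hence $\mathbb E'_u\tau_W\le T$ and $\mathbb E'_u\tau_W^+\le T+1$ for every new state $u$.

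**Step 4: contracted wells are shallow.** We show that for every $w\in W$,
$$\mathbb E'_w\tau_{W\setminus\{w\}}\le T_1:=16n^2(8n\Gamma+T).\tag{11}$$

Fix $w$ and drop the subscript. Let $U=B\setminus K$ and $y(U)=\sum_{v\in U}y(v)$. For $v\notin K$, put $F(v)=\sum_{u\in K}y(u)P(u,v)$, and let $p(v)$ be the probability that the chain $P$ started at $v$ is outside $B$ before it hits $K$. Splitting paths at their last visit to $K$ gives
$$y\Pi_U=FG_U,\qquad \ell=Fp,\qquad F\mathbf1\le\ell+y(U).$$
Define $\tilde F\approx_\delta F$ in the same way from $\tilde y$. The first step of $P'$ from $w$ chooses $v$ with probability proportional to $\tilde F(v)$ and moves to $[v]$.

Run $P'$ from $w$ until it returns to $w$ or leaves $\{w\}\cup U$. This attempt has expected length $(\tilde F\mathbf1+\tilde FG_U\mathbf1)/\tilde F\mathbf1$, and it ends by leaving with probability $\tilde Fp/\tilde F\mathbf1$. By Wald's identity and (9), the expected time to leave $\{w\}\cup U$ is
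$$\frac{\tilde F\mathbf1+\tilde FG_U\mathbf1}{\tilde Fp}\le e^{2\delta}\,\frac{\ell+2y(U)}{\ell}\le8n\Gamma.$$

After leaving, the chain is either at another terminal, or at a state $v\notin B$ outside all cores. In the second case it hits a terminal in expected time at most $T$. We bound from below the probability that this terminal is not $w$.

For $u\in K\setminus\{w\}$ we have
$$h(w,u)\big(1-\omega(u,w)\big)\le1-R(w,w)\le\ell,\qquad h(w,u)\ge\frac{y(u)}T\ge\frac{\Gamma\ell}{2T}.$$
So $1-\omega(u,w)\le2T/\Gamma\le1/(16n^2)$ throughout $K$. Conditioning on the first core entered, and using (8),
$$\frac1{8n^2}\le1-\omega(v,w)\le{\Pr}'_v[X_{\tau_W}\ne w]+\frac1{16n^2}.$$

Thus a round of leaving $\{w\}\cup U$ and then hitting $W$ has expected length at most $8n\Gamma+T$. It ends at another terminal with probability at least $1/(16n^2)$. This proves (11).

**Step 5: dropping terminals.** Choose a uniformly random subset $S\subseteq W$. Put $\sigma=1/(8T_1)$ and
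$$\varphi(u)=\mathbb E'_u(1-\sigma)^{\tau_S},$$
with $\varphi=0$ if $S$ is empty. Off $S$, this function solves a linear system in a principal submatrix of the $8T_1$-transient matrix $(1-\sigma)P'$. Compute it within $1/16$ by Fact 4. *Drop* each $w\in W\setminus S$ whose estimate is at least $5/16$.

Fix $w$, and let $\xi$ be the law of the first other terminal that $P'$ reaches from $w$. By symmetry, with probability at least $1/4$ we have both $w\notin S$ and $\xi(S)\ge1/2$. In that case (11) gives $\varphi(w)\ge1/2-\sigma T_1=3/8$, so $w$ is dropped.

The expected fraction of terminals dropped is therefore at least $1/4$. So the fraction is at least $1/8$ with probability at least $1/7$. Resample $S$ until this happens, and let $W'\supseteq S$ be the remaining terminals.

Every dropped $w$ has $\varphi(w)\ge1/4$. That is, with probability at least $1/4$ the chain started at $w$ reaches $S$ by an independent geometric time of mean at most $8T_1$. In particular $S\ne\emptyset$. Alternately running to $W$ and running for such a geometric time gives, for every $u$,
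$$\mathbb E'_u\tau^+_{W'}\le4(T+1+8T_1)\le25096\,n^3T/\delta\le T'.\qquad∎$$

**Proof of Theorem 1.** Put $\delta=\epsilon/(16n^2)$. Starting from $(P,V,1)$, apply Lemma 9 until one terminal $w$ remains. This takes at most $\min\{n,\log_{8/7}n\}$ rounds. Throughout,
$$\log T=O(\log n\cdot\log(n/\epsilon)),$$
so each round takes expected time $m\,\mathrm{polylog}(m/\epsilon)$.

In the last instance, $G(w,\cdot)$ is an invariant measure by (7). Compute it to accuracy $\epsilon/8$ by Proposition 8, and undo the contractions using the factors $c(v)$. The result approximates a multiple of $\pi$ to accuracy $2n^2\delta+\epsilon/8\le\epsilon/4$. Normalizing at most doubles this error. ∎

**Proof of Theorem 2.** We may assume $b\ne0$. Take $A$ as the rates on $V$. Add a state $0$, with rate $b(v)$ from $0$ to $v$ and rate $s(u)$ from $u$ to $0$.

Since $M$ is nonsingular, every state can reach $0$. The states reachable from $0$ therefore form an irreducible chain. Its balance equations give $(b^\top M^{-1})(v)=\pi(v)/\pi(0)$, and the other entries of $b^\top M^{-1}$ are zero. So Theorem 1 computes $b^\top M^{-1}$.

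By Fact 5, this representation also shows the following. If every entry of $A$, $s$ and $b$ changes by a factor in $[e^{-\delta},e^{\delta}]$, then every entry of $b^\top M^{-1}$ changes by a factor in $[e^{-2n\delta},e^{2n\delta}]$.

For $M^{-1}b$, let $\nu=\mathbf1^\top M^{-1}>0$ and $\hat M=\mathrm{diag}(\nu)^{-1}M^\top\mathrm{diag}(\nu)$. This matrix has the same form as $M$, with
$$\hat A(v,u)=\nu(u)A(u,v)/\nu(v),\qquad \hat s(v)=1/\nu(v).$$
With $\hat b(v)=\nu(v)b(v)$, we have $(M^{-1}b)(u)=(\hat b^\top\hat M^{-1})(u)/\nu(u)$.

Compute $\nu$ to accuracy $\epsilon/(10n)$, and form $\hat A,\hat s,\hat b$ from these formulas. Solve the resulting system to accuracy $\epsilon/2$ and divide by the computed $\nu$. By the perturbation bound above, the total error is at most $\epsilon$. ∎

## 6. Perron roots

A positive vector $\phi$ with $A\phi\le s\phi$ certifies that $\rho(A)\le s$. The next lemma improves any such certificate that is not already nearly tight.

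**Lemma 10.** Let $0<\gamma\le1/10$. Let $B\ge0$ have size $m$, with $B\mathbf1\le\mathbf1$ and $\rho(B)\le1-7\gamma$. One can compute $\phi>0$ with $(1+\gamma)B\phi\le\phi$ in expected time $m\,\mathrm{polylog}(m/\gamma)$.

*Proof.* Write $B^{(a)}=(1+a\gamma)B$, with Green matrix $G^{(a)}$, and put $T=1/\gamma$. The matrix $Q=B^{(-1)}$ is $T$-transient, and $\rho(B^{(6)})\le1-\gamma$.

A diagonal entry of a nonnegative matrix is at most its spectral radius, so $G^{(6)}(v,v)\le T$. Moreover, $|\det(I-B^{(6)})|\ge\gamma^n$, and each row of $I-B^{(6)}$ has $\ell_1$ norm at most 3. By Cramer's rule, all entries of $G^{(6)}$ are at most $2^{\kappa_0}$, where $\kappa_0=\lceil n\log(3T)\rceil$. Put
$$J=\lceil\log\kappa_0\rceil+1,\qquad \kappa_j=2^{-j}\kappa_0,\qquad a_j=1+j/J,\qquad \delta=\gamma/(6J).$$
Increasing $a$ by $1/(2J)$ within $[1,2]$ multiplies $B^{(a)}$ by at least $1+\gamma/(2.4J)\ge e^{2\delta}$.

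We describe a recursive procedure $\mathrm{Scale}(U,j)$. It assumes that the entries of $G_U^{(6)}$ are at most $2^{\kappa_j}$. It returns $\phi>0$ on $U$ with $B^{(a_j)}_{UU}\phi\le\phi$. The lemma is the case $\mathrm{Scale}(V,0)$.

Let $a=a_j+1/(2J)$ and $\phi^*=G_U^{(a)}\mathbf1$. On $U$ we have $\phi^*\ge\mathbf1$ and $B^{(a)}_{UU}\phi^*\le\phi^*$. So it suffices to return any $\phi\approx_\delta\phi^*$. Put
$$\Delta=\left\lfloor\frac{\kappa_j}{4c_0J\log^2(2m)}\right\rfloor.$$

**Base case.** If $\Delta<\log(8mT)$, then $\kappa_j=\mathrm{polylog}(m/\gamma)$, and Fact 4 computes $\phi$. This case is reached by depth $J-1$.

**Recursive case.** Otherwise apply Proposition 7 to $Q_{UU}$, with this $\Delta$ and $\beta=1/J$. Answer its queries by Proposition 8 with accuracy $1/4$, at a cost that does not depend on $D$. We have $D\le\kappa_j/4$.

For $u,v$ in one cluster $C$, inequality (1) and Proposition 7(b) give
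$$G_C^{(6)}(u,v)\le G_U^{(6)}(u,v)\le\frac{T^2}{G_U^{(6)}(v,u)}\le T^22^D\le2^{\kappa_{j+1}}.$$
So we may call $\mathrm{Scale}(C,j+1)$. Conjugating $B^{(a)}_{CC}$ by the diagonal matrix of the returned vector makes its row sums at most $e^{-2\delta}\le1-\delta$. Proposition 8 can therefore apply $G_C^{(a)}$ to any nonnegative vector, to relative accuracy, in nearly linear time.

Concatenate $t$ copies of the cluster sequence, where
$$t=\left\lceil\frac{\kappa_j+\log(16nT/\delta^2)}{\Delta}\right\rceil=\mathrm{polylog}(m/\gamma).$$
Consider the paths in $U$ that start at $u$ and are not covered by this long sequence. By (3) and Proposition 7(c), their total $Q$-weight is at most $2^{-t\Delta}T$. Their total $B^{(6)}$-weight is at most $n2^{\kappa_j}$.

Since $(1+a\gamma)^2\le(1+2\gamma)^2\le(1-\gamma)(1+6\gamma)$, the $B^{(a)}$-weight of each path is at most the geometric mean of its other two weights. By Cauchy–Schwarz, the uncovered paths have total $B^{(a)}$-weight at most
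$$\sqrt{2^{-t\Delta}\,T\,n\,2^{\kappa_j}}\le\delta/4.$$
So the total $B^{(a)}$-weight of the covered paths from $u$ approximates $\phi^*(u)$ to accuracy $\delta/2$.

By (3), these totals can be computed as follows. Start with $\psi=0$ and go through the long sequence backwards. At cluster $C$, replace the coordinates of $\psi$ in $C$ by those of
$$G_C^{(a)}\big(\mathbf1+B^{(a)}\Pi_{U\setminus C}\psi\big).$$
There are at most $2mt$ updates. Their coefficients are nonnegative, so relative errors add. Performing each to accuracy $\delta/(4mt)$ gives $\phi\approx_\delta\phi^*$.

Apart from its recursive calls, $\mathrm{Scale}(U,j)$ costs $\mathrm{polylog}(m/\gamma)$ times the size of $B_{UU}$. These sizes sum to at most $(1+1/J)^Jm\le3m$ at each of the at most $J$ depths. ∎

**Proof of Theorem 3.**

*An initial certificate.* For each nonzero entry put $w_{uv}=\lceil\log A(u,v)\rceil$. By binary search with Fact 6, find the least integer $k$ for which the lengths $k-w_{uv}$ have no negative cycle. Let $p$ be the distances from one vertex under these lengths, and put $\phi(v)=2^{p(v)}$.

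Then $A(u,v)\phi(v)\le2^k\phi(u)$, so $A\phi\le s\phi$ for $s=n2^k$. By minimality of $k$, some cycle has geometric mean weight above $2^{k-2}$. Hence $s\le4n\rho(A)$.

*Improving it.* Start with $\gamma=1/10$. Let $\Phi=\mathrm{diag}(\phi)$ and $B=\Phi^{-1}A\Phi/s$. Run the algorithm of Lemma 10 on $B$ up to $O(\log(m/\epsilon))$ times. Abort each run at twice its expected time bound, and check each output.

If a valid vector is found, multiply $\phi$ by it entrywise and divide $s$ by $1+\gamma$. If none is found, conclude that
$$\rho(A)>(1-7\gamma)s.\tag{12}$$
In that case stop if $\gamma\le\epsilon/(100n)$, and halve $\gamma$ otherwise.

While these conclusions are correct, there are $O(\log(2n))$ improvements for the first value of $\gamma$, and $O(1)$ for each later value. By a union bound, all the conclusions are correct with probability at least $3/4$.

*A two-sided certificate.* Assume (12) holds at the end. Then $Q=(1-\gamma)B$ is $1/\gamma$-transient and $\rho(Q)\ge1-8\gamma$. So some column of its Green matrix has sum at least $1/(8\gamma)$.

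Use Proposition 8 to find a column $v$ with sum at least $1/(16\gamma)$. Since $G(u,v)\le G(v,v)$ for all $u$,
$$G(v,v)\ge\frac1{16n\gamma}\ge\frac6\epsilon.$$
The vector $\psi=G\mathbf1_{\{v\}}$ is positive by irreducibility, and $Q\psi=\psi-\mathbf1_{\{v\}}$. Hence $(1-\epsilon/6)\psi\le Q\psi\le\psi$.

Compute $\tilde\psi\approx_{\epsilon/4}\psi$ by Proposition 8. Then $A\Phi\tilde\psi$ and $s\Phi\tilde\psi$ agree within a factor $1+\epsilon$ in every entry. Check this, and restart if the check fails or if the run exceeds a suitable constant multiple of the time bound. The Collatz–Wielandt inequalities give $s\approx_\epsilon\rho(A)$. This proves part 1.

For part 2, first let $A\ne0$ be irreducible. Part 1 with accuracy $\gamma/4$ gives $A\phi\le(1-\gamma/2)\phi$. Conjugate $A$ by $\mathrm{diag}(\phi)$ and apply Proposition 8. In general, solve the strong components in reverse topological order, each to accuracy $\epsilon/n$. All substitutions have nonnegative coefficients, so the errors add. ∎

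## 7. Finite precision

Theorems 1 and 2 do not rely on arithmetic with long numbers.

**Proposition 11.** Suppose the nonzero inputs to Theorem 1 or 2 lie in $[2^{-\Lambda},2^\Lambda]$, where $\Lambda\ge1$. Outside the calls to Fact 4, the algorithm can use floating-point numbers with $p=\mathrm{polylog}(m/\epsilon)$ significant bits and $\log\Lambda+\mathrm{polylog}(m/\epsilon)$ exponent bits. Each call to Fact 4 can be made on a substochastic matrix and a right-hand side with $O(p)$-bit fixed-point entries.

*Proof.* All lifetime bounds and inverse accuracies in the algorithm are at most $2^{\mathrm{polylog}(m/\epsilon)}$. Choose $p$ larger than their logarithms by a sufficiently large factor.

*Solver calls.* Round $Q$ down to $\tilde Q$, with error at most $2^{-p}$ per entry. The identity $G-\tilde G=\tilde G(Q-\tilde Q)G$ bounds the change in each Green entry by $nT^22^{-p}$. The right-hand side can be rescaled and rounded in the same way. The tests in §3 and §5 already allow for approximate values.

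*Sweeps.* The updates in §4 only add and multiply nonnegative numbers. Over all pushes, rounding therefore perturbs $x$, $r$ and $z$ by factors whose product is $e^{\pm O(m^2N2^{-p})}$. The proof has room for this. Inequality (5) and the final error bound have constant slack, and the threshold was shown to fall by a factor 4 where a factor 2 was used.

*Contractions.* Regard the stored rates as defining each chain exactly. The contracted rates are computed without subtraction, so they are within $e^{\pm O(m2^{-p})}$ of those analysed in Lemma 9. By Fact 5 and the perturbation bound in the proof of Theorem 2, invariant measures and expected hitting times then change by $e^{\pm O(nm2^{-p})}$. The slack in $T'$ and in the final accuracy absorbs this. The reductions in the proof of Theorem 2 are also subtraction-free.

*Exponents.* Suppose the positive rates in a round lie in $[2^{-\Lambda'},2^{\Lambda'}]$. In a push, $y$ is $\theta$ times an $O(p)$-bit fixed-point vector. So each push widens the range of exponents by $O(p+\Lambda')$, and a round multiplies $\Lambda'$ by at most $\mathrm{poly}(m/\epsilon)$. There are $O(\log n)$ rounds. ∎

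The bit complexity of Theorems 1 and 2 is therefore that of the additive solver, up to a factor $\mathrm{polylog}(m\Lambda/\epsilon)$. The nearly linear solver of [C18] is analysed there only in exact arithmetic. With the almost-linear solver of [C17], which [GNY] use for their bit complexity bounds, Theorems 1 and 2 take $m^{1+o(1)}\mathrm{polylog}(m\Lambda/\epsilon)$ bit operations.
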